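\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[T1]{fontenc}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ran}{Ran}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The range of the quadratic approximation]{The exact range of the quadratic approximation for non-selfadjoint operators with double characteristics}
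\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how far from a doubly characteristic value the eigenvalues of a non-selfadjoint semiclassical operator follow its quadratic approximation. In every dimension, the critical distance is $h\log(1/h)$ for smooth symbols and $h^{(2s-2)/(2s-1)}$ for symbols of Gevrey class $s>1$. Below it, and for non-resonant frequencies, we obtain all the eigenvalues modulo $\cO(h^\infty)$. Above it, when the quadratic approximation is elliptic, a random $h$-independent term of the same regularity spreads the eigenvalues according to the phase space Weyl law. For analytic symbols, the underlying reduction to a finite matrix holds in a fixed disk.
\end{abstract}

\maketitle

\section{Introduction}

The rate at which the solutions of a dissipative equation $(\partial_t+P)u=0$ settle down is read from the bottom of the spectrum of $P$. For the Kramers--Fokker--Planck equation \cite{HSS}, or for a Schr\"odinger operator with a complex potential, this part of the spectrum comes from the points of phase space where the symbol vanishes to second order. Near such a point, $P$ is modelled by the quantization $q^w(x,hD_x)$ of a complex quadratic form. The eigenvalues of the model are the numbers
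$$h\sum_{j=1}^n\lambda_j\Big(\alpha_j+\frac12\Big),\qquad \alpha\in\nn^n,$$
for some complex frequencies $\lambda_1,\dots,\lambda_n$, see \cite{S74,HPS0}. In the selfadjoint case, the model remains relevant far beyond the first eigenvalues. For smooth symbols and non-resonant frequencies, a Birkhoff normal form describes the spectrum up to the energy $h^\delta$, for any $\delta>0$ \cite{S92}.

Without selfadjointness, the model is fragile. The spectrum of $-h^2\partial_x^2+e^{i\theta}x^2$ lies on a ray, whereas its resolvent is exponentially large inside a whole sector \cite{Da,DSZ}. Accordingly, there are two candidates for the density of the eigenvalues of $P$:
\begin{equation}\label{laws}
\int\varphi\,d\nu_{\cc}=\int_{\rr_+^n}\varphi(\lambda\cdot I)\,dI,\qquad
\int\varphi\,d\nu_{\rr}=\frac1{(2\pi)^n}\int_{\rr^{2n}}\varphi(q(X))\,dX .
\end{equation}
We call them the \emph{complex} and the \emph{real Weyl law}. The first counts the eigenvalues of the model. Laws of this kind are known for analytic operators in dimensions one and two \cite{Hi,MS}. The second measures volumes in phase space, and laws of that kind are known for randomly perturbed operators \cite{HaS,BMS}. The two are compared in \cite{S08}.

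The lowest eigenvalues of $P$ always follow the model, and the purpose of this work is to find where they stop doing so. The answer depends on the regularity of the symbol. About $(\log(1/h))^n$ eigenvalues follow the model for a smooth symbol, and about $h^{-n/(2s-1)}$ for a symbol of Gevrey class $s$. Beyond these, the real Weyl law typically takes over.

\section{Setting of the analysis}\label{setting}

Let $S(1)$ be the class of symbols on $\rr^{2n}$ whose derivatives of all orders are bounded, uniformly for $0<h\leq1$. We refer to \cite{DS} for the associated calculus. We consider
\begin{equation}\label{H1}
P=p^w(x,hD_x;h),\qquad p\sim\sum_{j\geq0}p_jh^j\ \text{ in } S(1),
\end{equation}
and we assume that
\begin{equation}\label{H2}
\re p_0(X)>0\ \text{ for } X\neq0,\qquad \liminf_{|X|\to\infty}\re p_0(X)>0,
\end{equation}
\begin{equation}\label{H3}
p_0(X)=q(X)+\cO(|X|^3),
\end{equation}
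where $q$ is a quadratic form whose singular space is zero (see the Appendix). The spectrum of $P$ near $0$ then consists, for small $h$, of isolated eigenvalues. These are always counted with their algebraic multiplicities.

These assumptions allow subelliptic forms of Kramers--Fokker--Planck type. They also cover the elliptic forms considered in \cite{PPS}. Indeed, if $q$ is elliptic, then $\im q$ is definite on the kernel of $\re q$. Multiplying $P$ by a suitable constant close to $1$ therefore makes $\re q$ positive definite and preserves \eqref{H2}.

For $1\leq s<\infty$, we say that $p$ is \emph{of class $s$} if
\begin{equation}\label{H4}
|\partial_X^\gamma p(X;h)|\leq C^{1+|\gamma|}\,\gamma!^{\,s},\qquad \gamma\in\nn^{2n},\ X\in\rr^{2n},
\end{equation}
uniformly for small $h$. Every symbol \eqref{H1} is of class $\infty$. We set
\begin{equation}\label{mus}
\mu_s(h)=h^{\frac{2s-2}{2s-1}}\quad(1\leq s<\infty),\qquad \mu_\infty(h)=h\log\frac1h .
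\end{equation}

Let us recall what is known. Hitrik and Pravda-Starov \cite{HPS1,HPS2} showed that the eigenvalues in a disk $D(0,Ch)$ are close to $h\Sigma$, where $\Sigma=p_1(0)+\Spec(q^w(x,D_x))$, and gave their asymptotic expansions. In the elliptic case, Parmeggiani and Pravda-Starov \cite{PPS} reduced the resolvent estimates near each point of $h\Sigma$ to estimates for a matrix of fixed size. Malkov \cite{Ma} has recently obtained resolvent estimates in $D(0,Ch)$ under more general dynamical assumptions. For larger disks, Viola \cite{V1,V2} proved the bound $\|(P-z)^{-1}\|=\cO(h^{-1-\rho})$, away from the eigenvalues of the model, when
$$|z|\leq c\,h\Big(\log\log\frac1h\Big)^{1/n}.$$
To our knowledge, larger disks have been reached only under analyticity assumptions. This includes dimension one \cite{Hi,Re}, dimension two \cite{MS}, barrier top resonances in disks of radius $h^\delta$ \cite{KK}, and exactly quadratic operators \cite{HSV,V3}.

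The difficulty at a distance $\mu\gg h$ from the origin is the following. The cubic remainder has size $\mu^{3/2}$, while the spectral projections of the model may have norm $e^{C\mu/h}$. Direct perturbation theory thus stops at a small multiple of $h\log(1/h)$, whatever the regularity. We use instead two different norms. The modes of degree $\cO(\mu/h)$ are measured in a norm making the Hermite-type basis of the model orthonormal. The higher modes are controlled by commuting $P$ with about $\mu/h$ annihilation operators. Passing from one norm to the other costs $e^{C\mu/h}$. This loss is compensated by the off-diagonal decay of the matrix of $P$ as long as $\mu\leq c\,\mu_s(h)$.

Several ingredients come from earlier work. Truncating a Taylor expansion at a degree of order $\mu/h$ is an idea of \cite{GS,HSV}. Gaining positivity by differentiating the equation is in the spirit of \cite{BE}. The exponent $1/(2s-1)$ already appears in the remainders of the Gevrey calculus \cite{HLSZ}. We use plurisubharmonicity in a coupling constant as in \cite{Ch}, and we lift small singular values as in \cite{HaS}.

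The results are stated in Section~\ref{statement}. Section~\ref{cases} derives the consequences of the main reduction, Theorem~\ref{th1}, which is proved in Section~\ref{proof1}. The real Weyl law is proved in Section~\ref{proof2}. The Appendix collects the facts on quadratic operators that we need.

\section{Statement of the main results}\label{statement}

As recalled in the Appendix, we may write
\begin{equation}\label{Q}
Q:=q^w(x,D_x)=\sum_{j,k}\Lambda_{jk}b_ja_k+\frac12\tr\Lambda,
\end{equation}
where $a_j,b_j$ are linear in $(x,D_x)$, with $[a_j,b_k]=\delta_{jk}$ and $[a_j,a_k]=[b_j,b_k]=0$. The eigenvalues $\lambda_j$ of $\Lambda$ have positive real parts. We take $\Lambda$ in Jordan form, with off-diagonal entries so small that
\begin{equation}\label{c0}
\tfrac12(\Lambda+\Lambda^*)\geq 2c_0,\qquad c_0=\tfrac14\min_j\re\lambda_j .
\end{equation}
There are Gaussians $\phi,\psi$ with $a_j\phi=0$, $b_j^*\psi=0$ and $(\phi,\psi)=1$. The two systems
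$$\phi_\alpha=\alpha!^{-1/2}b^\alpha\phi,\qquad \psi_\alpha=\alpha!^{-1/2}(a^*)^\alpha\psi$$
are biorthonormal. We call $|\alpha|$ the \emph{level} of $\alpha$. We put $\cF_L=\ell^2(\{|\alpha|\leq L\})$, and denote by $[T]_L$ the matrix $((T\phi_\beta,\psi_\alpha))_{\alpha,\beta}$ acting on $\cF_L$.

Let $T_k$ be the Weyl quantization, with $h=1$, of the polynomial
$$\sum_{2j+|\gamma|=k}\frac{p_j^{(\gamma)}(0)}{\gamma!}X^\gamma .$$
Thus $T_2=Q+p_1(0)$, and we set $N_3=hT_2$.

The frequencies are \emph{non-resonant} if $\lambda\cdot k\neq0$ for all $k\in\zz^n\setminus\{0\}$. In that case $\Lambda$ is diagonal and $[Q,b^\alpha a^\beta]=\lambda\cdot(\alpha-\beta)\,b^\alpha a^\beta$. The Birkhoff procedure then removes, order by order, the monomials with $\alpha\neq\beta$. It yields polynomials $G_k$ in $(a,b)$ of degree at most $k$ and a formal power series
$$f(I;h)=\lambda\cdot I+hp_1(0)+\cO\big((I,h)^2\big)$$
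such that, as formal series in $h^{1/2}$ and for every $K\geq3$,
\begin{equation}\label{BNF}
e^{\ad G}\sum_{k\geq2}h^{k/2}T_k=N_K+\cO(h^{K/2}),\qquad G=\sum_{3\leq k<K}h^{\frac k2-1}G_k .
\end{equation}
Here $N_K=f_K\big(h(b_1a_1+\frac12),\dots,h(b_na_n+\frac12);h\big)$, and $f_K$ is the part of $f$ of degree less than $K/2$. For $K=3$, identity \eqref{BNF} holds with $G=0$ for arbitrary frequencies.

\begin{theorem}\label{th1}
Let $P$ satisfy \eqref{H1}--\eqref{H3}, with a symbol of class $s\in[1,\infty]$. There are constants $A\geq 1/c_0$, $C_*>0$ and $c_*>0$ with the following property. If $s=\infty$, then $c_*$ may be chosen arbitrarily large.

Let $K=3$, or let $K>3$ and the frequencies be non-resonant. There exist $C_K,\eps_K>0$ such that, whenever
$$K^2h\leq\mu\leq\min\big(c_*\mu_s(h),\eps_K\big),$$
one can find an integer $L=A\mu/h+\cO(1)$ and a holomorphic family $E(z)$, $|z|<\mu$, of matrices on $\cF_L$ for which:
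\begin{itemize}
\item[$(i)$] the eigenvalues of $P$ in $D(0,\mu)$ are the zeros of $\det E(z)$, with the same multiplicities;
\item[$(ii)$] $\|E(z)-([N_K]_L-z)\|\leq C_K\mu^{K/2}$;
\item[$(iii)$] $\|(P-z)^{-1}\|\leq e^{C_*\mu/h}\|E(z)^{-1}\|$.
\end{itemize}
\end{theorem}

The essential point is that no exponential factor appears in $(ii)$. For analytic symbols, $\mu$ may be a small constant.

\begin{remark}\label{rem}
For $K=3$, the proof gives two supplements.

$(a)$ Suppose that $P$ depends affinely on a complex parameter $t$, with $q$ fixed and the assumptions uniform in $t$. Then the constants are uniform and $E$ is holomorphic in $(z,t)$.

$(b)$ Making the off-diagonal entries of $\Lambda$ smaller, by rescaling the $a_j$ and $b_j$, changes $C_*,c_*,C_3,\eps_3$. It changes neither $L$ nor $\det E$.
\end{remark}

From now on $\mu=\mu(h)$, and $\mu\ll\mu'$ means that $\mu/\mu'\to0$ as $h\to0$.

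\begin{theorem}\label{th2}
Under the assumptions of Theorem~\ref{th1}, let the frequencies be non-resonant and let $h\ll\mu\leq\frac12c_*\mu_s(h)$. If $s=1$, assume also that $\mu=\cO(h^\delta)$ for some $\delta>0$. Let $N\geq1$. For $K$ large enough and $h$ small, the eigenvalues of $P$ in $D(0,\mu)$ may be listed as $(z_\alpha)_{\alpha\in\mathcal A}$, with
$$\big|z_\alpha-f_K\big(h(\alpha+\tfrac12);h\big)\big|\leq h^N$$
and
$$\{\alpha;\ h|\lambda\cdot\alpha|\leq(1-o(1))\mu\}\subset\mathcal A\subset\{\alpha;\ h|\lambda\cdot\alpha|\leq(1+o(1))\mu\}.$$
Moreover, $\|(P-z)^{-1}\|\leq Ce^{C\mu/h}/\dist(z,\Spec(P))$ when $|z|<\mu$ and this distance is at least $h^N$.
\end{theorem}

The distribution of the eigenvalues $z_j$ at the scale $\mu$ is recorded by the measure
$$\nu_h(P)=\Big(\frac h\mu\Big)^n\sum_j\delta_{z_j/\mu}.$$
Convergence of these measures is tested against functions in $C_0^\infty(\cc)$.

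\begin{theorem}\label{th3}
Under the assumptions of Theorem~\ref{th1}, let $h\ll\mu\ll\mu_s(h)$.
\begin{itemize}
\item[$(i)$] If the $\lambda_j$ lie on one ray from the origin, or if $s>1$ and they are non-resonant, then $\nu_h(P)\to\nu_\cc$.
\item[$(ii)$] Let $\re q$ be positive definite and the frequencies be arbitrary. Put $P_t=tP+(1-t)(1-e^{-q^w(x,hD_x)})$. Then $\nu_h(P_t)\to\nu_\cc$ in measure with respect to $t\in[0,1]$.
\end{itemize}
\end{theorem}

For analytic symbols, $\mu$ may here tend to zero arbitrarily slowly.

We turn to the other side of the threshold. Assume that $\re q$ is positive definite, so that $\re p_0\geq c\min(1,|X|^2)$. Let $\varrho:\rr_+\to\,]0,1]$ be non-increasing and rapidly decreasing. Let $\chi$ be a cutoff function supported in the unit ball and equal to $1$ near $0$. We define
\begin{equation}\label{W}
W_\omega=\eps_0\,\chi\,(g_\omega-j^2g_\omega),\qquad g_\omega(X)=\sum_{l\in\zz^{2n}}\omega_l\,\varrho(|l|)\,e^{il\cdot X}.
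\end{equation}
Here $j^2g$ is the Taylor polynomial of degree two of $g$ at $0$, and the $\omega_l$ are independent and uniformly distributed in the unit disk. We fix $\eps_0>0$ so small that $|W_\omega|\leq\frac12\re p_0$ whenever $\sup|\omega_l|\leq3$. The symbol $W_\omega$ does not depend on $h$. The operator $P_\omega=P+W_\omega^w(x,hD_x)$ satisfies \eqref{H1}--\eqref{H3} with the same form $q$.

\begin{theorem}\label{th4}
Let $P$ satisfy \eqref{H1}--\eqref{H3}, with $\re q$ positive definite. Let $1<s\leq\infty$ and $\mu_s(h)\ll\mu\ll1$. If $s<\infty$, take $\chi$ of class $s$ and $\varrho(t)=e^{-t^{1/s}}$. If $s=\infty$, take $\varrho(t)=(1+t)^{-k(t)}$, where $k$ increases to infinity so slowly that $k(1/h)\ll\mu/\mu_\infty(h)$. Then $W_\omega$ is of class $s$ for every $\omega$, and
$$\nu_h(P_\omega)\longrightarrow\nu_\rr\quad\text{in probability.}$$
\end{theorem}

Thus, for non-resonant frequencies, the same operator obeys the complex law at the scales $h\ll\mu\ll\mu_s(h)$ and the real law at the scales $\mu_s(h)\ll\mu\ll1$ of Theorem~\ref{th4}. By Proposition~\ref{differ} below, these laws are different whenever $Q$ is not normal.

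Three questions remain open. We do not describe the transition at $\mu\asymp\mu_s(h)$. We do not locate individual eigenvalues in a fixed disk when $s=1$. Finally, we do not know whether the exceptional values of $t$ in Theorem~\ref{th3}$(ii)$ can be removed.

\section{Some study cases}\label{cases}

In this section we take Theorems~\ref{th1} and \ref{th4} for granted.

\subsection{Case of a diagonalizable Hamilton map}
If $\Lambda$ is diagonal, so is $[N_3]_L$. Theorem~\ref{th1} with $K=3$ then gives
$$\|(P-z)^{-1}\|\leq\frac{2e^{C_*\mu/h}}{\dist(z,h\Sigma)}\qquad\text{if } |z|<\mu,\quad \dist(z,h\Sigma)\geq2C_3\mu^{3/2}.$$
Let $0<\rho<1$. For every smooth symbol, Viola's bound $\cO(h^{-1-\rho})$ therefore holds for $|z|\leq c\rho\,h\log(1/h)$ and $\dist(z,h\Sigma)\geq h^{1+\rho/2}$.

\subsection{Case of non-resonant frequencies}
We prove Theorem~\ref{th2}. In all cases $\mu=\cO(h^\delta)$ for some $\delta>0$. We apply Theorem~\ref{th1} with radius $2\mu$, and with $K$ so large that
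$$E(z)=[N_K]_L-z+R(z),\qquad\|R(z)\|\leq\eps:=h^{N+n+1}.$$
The matrix $[N_K]_L$ is diagonal. It has $\cO(h^{-n})$ diagonal entries, namely
$$f_K\big(h(\alpha+\tfrac12);h\big)=h\lambda\cdot\alpha+\cO(h+\mu^2),\qquad|\alpha|\leq L .$$
Let $\Omega$ be the union of the open disks of radius $2\eps$ centered at these entries. Its connected components have diameter $\cO(h^{N+1})$. For $0\leq t\leq1$, the matrix $[N_K]_L-z+tR(z)$ is invertible outside $\Omega$. By the argument principle, each component with closure in $D(0,2\mu)$ contains as many zeros of $\det E$ as diagonal entries. This gives the labelling of the eigenvalues. Outside $\Omega$ we have $\|E(z)^{-1}\|\leq2/\dist(z,\Spec([N_K]_L))$, and the resolvent bound follows from Theorem~\ref{th1}$(iii)$.\qed

\subsection{Case of arbitrary frequencies}
We prove Theorem~\ref{th3}. The non-resonant case of $(i)$ follows from Theorem~\ref{th2}, applied with radius $R\mu$ for every fixed $R$. For the rest, we apply Theorem~\ref{th1} with $K=3$ and radius $R\mu$. For $|\zeta|<R$, we put
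$$u_h(\zeta)=\Big(\frac h\mu\Big)^n\log\Big|\det\frac{E(\mu\zeta)}\mu\Big|,\qquad u(\zeta)=\int_{I\in\rr_+^n,\ \sum I_j\leq AR}\log|\lambda\cdot I-\zeta|\,dI .$$
The function $u$ is continuous. In $D(0,R)$ we have $\Delta u_h=2\pi\nu_h(P)$ and $\Delta u=2\pi\nu_\cc$.

Let $\eta>0$. By Remark~\ref{rem}$(b)$, for small $h$ we may compute $\det(E(\mu\zeta)/\mu)$ from a matrix within distance $\eta$ of the diagonal matrix with entries $(h/\mu)\lambda\cdot\alpha-\zeta$. Hadamard's inequality gives
$$u_h(\zeta)\leq\Big(\frac h\mu\Big)^n\sum_{|\alpha|\leq L}\log\Big(\Big|\frac h\mu\lambda\cdot\alpha-\zeta\Big|+\eta\Big).$$
Outside the cone $\Gamma=\sum_j\rr_+\lambda_j$, the diagonal matrix has a bounded inverse and may be factored out. Letting $h\to0$ and then $\eta\to0$, we obtain
\begin{equation}\label{upper}
u_h\leq u+o(1)\ \text{ uniformly},\qquad u_h\to u\ \text{ on } D(0,R)\setminus\Gamma .
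\end{equation}
By \cite[Theorem 4.1.9]{Ho1}, the $u_h$ are precompact in $L^1_{\rm loc}$ as $h\to0$, and every limit equals $u$ outside $\Gamma$. If $\Gamma$ is a ray, every limit is $u$. This proves $(i)$.

For $(ii)$, Mehler's formula \cite{Ho2} shows that the symbol of $e^{-q^w(x,hD_x)}$ is $c(h)e^{-q_h}$. Here the number $c(h)$ and the quadratic form $q_h$ are analytic in $h$, with $c(0)=1$ and $q_0=q$. Since $\re q$ is positive definite, $P_t$ satisfies our assumptions uniformly for $t$ in a bounded convex complex neighborhood $V$ of $[0,1]$. Hence \eqref{upper} holds uniformly for the corresponding functions $u_{h,t}$. By Remark~\ref{rem}$(a)$, there are $\eps_h\to0$ such that
$$w_h(t)=\int_{|\zeta|<R/2}(u+\eps_h-u_{h,t})\,d\re\zeta\,d\im\zeta$$
is superharmonic on $V$ and has a nonnegative integrand.

The eigenvalues of $P_0$ near $0$ are $1-e^{-h\lambda\cdot(\alpha+1/2)}$, so $\nu_h(P_0)\to\nu_\cc$. Any limit of $u_{h,0}-u$ is therefore harmonic. It vanishes outside $\Gamma$, hence everywhere, and so $w_h(0)\to0$.

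The Green function of $V$ satisfies $\int_0^1G_V(t,y)\,dt\leq CG_V(0,y)$. Indeed, the left side is bounded for $y$ near $[0,1]$, and Harnack's inequality applies for the other $y$. The Riesz decomposition now gives $\int_0^1w_h(t)\,dt\leq Cw_h(0)\to0$. Applying $\Delta_\zeta$ proves $(ii)$.\qed

\subsection{Case of a non-normal quadratic approximation}

\begin{proposition}\label{differ}
If $\re q$ is positive definite and $Q$ is not normal, then $\nu_\rr\neq\nu_\cc$.
\end{proposition}

\begin{proof}
Orthonormalizing the generalized eigenfunctions of $Q$ gives an orthonormal system for which the numbers $(Qe_j,e_j)$ are the eigenvalues $z_j$. Jensen's inequality yields $\sum e^{-t\re z_j}\leq\tr e^{-t(\re q)^w}$. Multiplying by $t^n$ and letting $t\to0$, we get
\begin{equation}\label{fan}
\int e^{-\re z}d\nu_\cc\leq(2\pi)^{-n}\int e^{-\re q}dX=\int e^{-\re z}d\nu_\rr .
\end{equation}
The quadratic form $g=H_{\im q}\re q$ is not zero, since $Q$ is not normal. The forms $q_\eps=q\circ\exp(i\eps H_g)$ have the same frequencies as $q$, and $\re q_\eps=\re q+\eps H_{\im q}g+\cO(\eps^2|X|^2)$. An integration by parts gives
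$$\frac d{d\eps}\Big|_{\eps=0}\int e^{-\re q_\eps}dX=-\int g^2e^{-\re q}dX<0 .$$
As \eqref{fan} also holds for $q_\eps$, it is strict for $q$.
\end{proof}

Both measures are homogeneous, so they differ in every neighborhood of $0$. In Theorem~\ref{th4}, the convergence is almost sure along some sequence $h_j\to0$. Consider then any such $q$ with non-resonant frequencies, any $s>1$, and any $\mu_s(h)\ll\mu\ll1$. The conclusion of Theorem~\ref{th2} fails for some fixed symbol of class $s$ with quadratic approximation $q$. The radii \eqref{mus} are therefore optimal.

\subsection{Case of Schr\"odinger operators}
Let $H=-h^2\Delta+V$, where $V$ is of class $s$, $\re V\geq0$ and $\liminf_{|x|\to\infty}|V|>0$. Assume that $V$ vanishes only at $0$, with $\nabla V(0)=0$ and $\det V''(0)\neq0$. Then $P=H(1+H)^{-1}$ satisfies \eqref{H1}--\eqref{H3}, with $q=\xi^2+\frac12V''(0)x\cdot x$.

Condition \eqref{H4} is used below only through the resulting bounds on the norms of the operators $(\partial^\gamma p)^w$. Here these operators are the derivatives at $(y,\eta)=0$ of
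$$1-\big(1+(hD_x+\eta)^2+V(x+y)\big)^{-1}.$$
They satisfy the required bounds because Gevrey classes are stable under inversion. Theorems~\ref{th1}, \ref{th2} and \ref{th3}$(i)$ thus describe the spectrum of $H$ through the map $z\mapsto z/(1+z)$.

\section{Proof of Theorem~\ref{th1}}\label{proof1}

After a unitary dilation, we have $P=p^w(h^{1/2}x,h^{1/2}D_x;h)$. For $g\in S(1)$, we write $g^w$ for $g^w(h^{1/2}x,h^{1/2}D_x)$.

If $s=\infty$, we first replace $p$ by $\chi_0(h^{1/4}D_X)p$, where $\chi_0\in C_0^\infty$ equals $1$ near $0$. This changes $p$ by $\cO(h^\infty)$ in $S(1)$ and preserves \eqref{H1}--\eqref{H3}. The original symbol is restored at the end of the proof.

Let $\kappa_j$ be the largest norm of a $j$-fold commutator of $P$ with operators taken among $a_1,\dots,a_n,b_1,\dots,b_n$. The Gevrey regularity enters only through the next lemma.

\begin{lemma}\label{lem1}
For every $\tau\geq1$, there is $c(\tau)>0$, which is arbitrary if $s=\infty$, such that for every $K$,
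$$\sum_{j=K}^{2M}\tau^j\frac{M^{j/2}\kappa_j}{j!}\leq C_{K,\tau}\,(hM)^{K/2}$$
when $h$ is small and $hM\leq c(\tau)\mu_s(h)$.
\end{lemma}

\begin{proof}
Put $r=(hM)^{1/2}$. Each commutator differentiates the symbol once and brings a factor $h^{1/2}$. For $s<\infty$, the Calder\'on--Vaillancourt theorem gives $\kappa_j\leq C^{j+1}h^{j/2}j!^s$. Since $j!\leq K!\,(2M)^{j-K}$, the $j$-th term is at most $C_{K,\tau}r^K(C\tau rM^{s-1})^{j-K}$. It remains to observe that
$$rM^{s-1}=\big(hM/\mu_s(h)\big)^{s-\frac12}.$$
For $s=\infty$, Bernstein's inequality gives $\kappa_j\leq C_Kh^{j/2}(Ch^{-1/4})^{j-K}$ for $j\geq K$, and $rh^{-1/4}\to0$.
\end{proof}

We set
$$d=\lceil A_0\mu/h\rceil,\qquad m=A_1d,\qquad M=8m,\qquad r=(hM)^{1/2}\asymp\mu^{1/2},$$
where the large integers $A_0,A_1$ are chosen below. We define
$$R_+u=\big((u,\psi_\alpha)\big)_{|\alpha|\leq M}\in\cF_M,\qquad R_-w=\sum_{|\alpha|\leq M}w_\alpha\phi_\alpha .$$
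Then $R_+R_-=1$ and $[T]:=[T]_M=R_+TR_-$. We denote by $\Pi_k$ the projection of $\cF_M$ onto the levels at most $k$.

We use the number operators $\cN,\cN'$ and the notation $a^{\otimes k}$ of the Appendix, together with the norm
$$\|u\|_d=\|(1+\cN/d)^{d/2}u\|.$$
By \eqref{A1}, we have $|R_+u|\leq C^m\|u\|$ and $\|R_-w\|_d\leq C^m|w|$. We begin with the high modes.

\begin{lemma}\label{lem2}
Let $A_0$ and $A_1$ be large enough. Let $\mu$ be small, with $h\leq\mu\leq c\,\mu_s(h)$, where $c$ is small if $s<\infty$. Then
$$\|u\|_d\leq C^m\big(h^{-1}\|(P-z)u\|_d+|\Pi_mR_+u|\big),\qquad|z|\leq\mu,\ u\in\mathscr S(\rr^n).$$
\end{lemma}

\begin{proof}
Put $v=a^{\otimes d}u$. By \eqref{A3}, there is $C_1$ such that
\begin{equation}\label{Y}
\|a^{\otimes(d-j)}u\|\leq(C/d)^{j/2}\,Y,\qquad Y:=\|v\|+(C_1d)^{d/2}\|u\| .
\end{equation}
The Leibniz formula gives $a^{\otimes d}Pu=Pv+\sum_{j=1}^d\mathcal L_j$. Here $\mathcal L_j$ is a sum of $\binom dj$ terms, each obtained by applying the $j$-fold commutators of $P$ with the $a_i$ to $a^{\otimes(d-j)}u$. By \eqref{Y} and Lemma~\ref{lem1},
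$$\sum_{j\geq3}\|\mathcal L_j\|\leq\sum_{j=3}^d\frac{d^j}{j!}\,n^{j/2}\kappa_j\,(C/d)^{j/2}\,Y\leq C(hd)^{3/2}Y .$$
For $j=1,2$, we use $[a_i,Q]=\sum_k\Lambda_{ik}a_k$. Taylor's formula gives
\begin{align*}
[a_i,P]&=h\sum_k\Lambda_{ik}a_k+h\sum_\nu g_{i\nu}^wX_\nu+\cO(h^{3/2}),\\
[a_i,[a_k,P]]&=h\,\tilde g_{ik}^w+\cO(h^2).
\end{align*}
The $X_\nu$ are the components of $(x,D_x)$, and the symbols $g_{i\nu},\tilde g_{ik}\in S(1)$ vanish at the origin.

By the sharp G\aa rding inequality, $\Xi^2:=\re(Pv,v)+C_0h\|v\|^2$ is nonnegative for some $C_0$. Let $g\in S(1)$ vanish at $0$ and let $\eta>0$. By \eqref{H2}, we have $|g|^2\leq\frac12\eta^2+C_\eta\re p_0$. Another use of the sharp G\aa rding inequality gives, for small $h$,
$$\|\bar g^wv\|\leq\eta Y+C_\eta\Xi .$$
Each $X_\nu$ is a combination of the $a_i$ and $a_i^*$, so $\|X_\nu a^{\otimes(d-1)}u\|\leq CY$. By \eqref{c0}, the terms containing $\Lambda$ contribute at least $2c_0hd\|v\|^2$ to $\re(\mathcal L_1,v)$. Collecting these estimates, we find
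\begin{multline*}
\re\big(a^{\otimes d}(P-z)u,v\big)\geq\Xi^2+(2c_0hd-C_0h-\mu)\|v\|^2\\
-Chd\,Y(\eta Y+C_\eta\Xi)-C(hd)^{3/2}Y^2 .
\end{multline*}
We take $A_0$ large, then $\eta$ small, and then $hd\asymp\mu$ small. The right side is then at least $c_0hd\,(\|v\|^2-Y^2/8)$. Distinguishing the cases $\|v\|\geq Y/2$ and $\|v\|<Y/2$, we get
$$\|a^{\otimes d}u\|\leq\frac2{c_0hd}\|a^{\otimes d}(P-z)u\|+(C_1d)^{d/2}\|u\| .$$
In view of \eqref{A1} and \eqref{A2}, this implies
\begin{equation}\label{ext}
\|u\|_d\leq C^d\big(h^{-1}\|(P-z)u\|_d+\|u\|\big).
\end{equation}

Finally, $u-R_-\Pi_mR_+u$ is orthogonal to the $\psi_\alpha$ with $|\alpha|\leq m$, and these span the range of $1_{[0,m]}(\cN')$. Using \eqref{A2} for $b^*$, and then \eqref{A1}, we obtain
$$\|u\|\leq C^m|\Pi_mR_+u|+C^d(d/m)^{d/2}\|u\|_d .$$
The constants here and in \eqref{ext} do not depend on $A_1=m/d$. For $A_1$ large, the last term is therefore absorbed when this inequality is inserted in \eqref{ext}.
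\end{proof}

We fix $A_0,A_1$ so that Lemma~\ref{lem2} holds for both $P$ and $P^*$, and turn to the low modes. Let $\tau\geq1$ be a constant to be chosen. From now on, \emph{constants $C$ are independent of $\tau$ and $K$}, whereas constants $C_K$ may depend on both. We take $c_*$ such that Lemma~\ref{lem1} applies with $2ne\tau$ in place of $\tau$. The number $r$ is taken small in terms of $\tau$ and $K$, which defines $\eps_K$. Note that $m\geq K^2$.

For a matrix $B$ on $\cF_M$, let $B^{(l)}$ be the part of $B$ that changes the level by $l$. For such a matrix, and for a polynomial $T=\sum c_{\alpha\beta}b^\alpha a^\beta$, we put
$$\|B\|_\tau=\sum_l\tau^{|l|}\|B^{(l)}\|,\qquad|T|_\tau=\sum|c_{\alpha\beta}|\,(\tau M^{1/2})^{|\alpha+\beta|}.$$
The first norm is submultiplicative, and
\begin{equation}\label{offdiag}
\|[T]\|_\tau\leq|T|_\tau,\qquad\|\Pi_kB(1-\Pi_{k+l})\|\leq\tau^{-l}\|B\|_\tau .
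\end{equation}
With $G$ as in \eqref{BNF}, we set
$$U=e^{[G]},\qquad B=U[P]U^{-1}.$$
Since $|G|_\tau\leq C_KrM$, we have $\|U^{\pm1}\|_\tau\leq e^M$.

\begin{lemma}\label{lem3}
We have $\|\Pi_{4m}(B-[N_K])\|_\tau\leq C_Kr^K$.
\end{lemma}

\begin{proof}
In $(a^\delta Pb^\gamma\phi,\psi)$, we commute the $a_j$ to the right and the $b_j$ to the left. This gives the exact identity
$$[P]=\Big[\sum_{|\alpha+\beta|\leq2M}c_{\alpha\beta}b^\alpha a^\beta\Big],\qquad c_{\alpha\beta}=\frac{(-1)^{|\beta|}}{\alpha!\,\beta!}\big((\ad_a^\alpha\ad_b^\beta P)\phi,\psi\big).$$
We have $\sum_{|\alpha+\beta|=j}|c_{\alpha\beta}|\leq C(2n)^j\kappa_j/j!$. For $|\alpha+\beta|<K$, Taylor's formula shows that $c_{\alpha\beta}$ differs by $\cO(h^{K/2})$ from the corresponding coefficient of $\sum_{k<K}h^{k/2}T_k$, because the Wigner function of $(\phi,\psi)$ is a Schwartz function. Lemma~\ref{lem1} now yields a polynomial $\mathcal R$ such that
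\begin{equation}\label{taylor}
[P]=\sum_{2\leq k<K}h^{k/2}[T_k]+[\mathcal R],\qquad|\mathcal R|_{e\tau}\leq C_Kr^K .
\end{equation}

We claim that, for every polynomial $T$ and every $\nu\geq0$,
\begin{equation}\label{lie}
\frac1{\nu!}\big\|\Pi_{4m}\ad_{[G]}^\nu[T]\big\|_\tau\leq(C_Kr)^\nu|T|_{e\tau}.
\end{equation}
We may assume that $T$ is a monomial of degree $j$. Put $j'=j+\nu K$.

If $j'\leq4m$, no intermediate level exceeds $M$, so that $\Pi_{4m}\ad_{[G]}^\nu[T]=\Pi_{4m}[\ad_G^\nu T]$. Let $T'$ be a monomial of degree at most $j'$. Every term of $[G,T']$ involves $i$ contractions for some $1\leq i<K$. These contribute a factor at most $C_Kj'^{\,i}$ and lower the degree by $2i$. Hence
$$|[G,T']|_\tau\leq C_K\frac{j'}M|G|_\tau|T'|_\tau\leq C_Krj'|T'|_\tau .$$
If $j'>4m$, the norm of $\ad_{[G]}$ is at most $2|G|_\tau\leq C_Krj'$ as well. In both cases, the left side of \eqref{lie} is at most $(C_Krj')^\nu|T|_\tau/\nu!$. Since $j'^{\,\nu}/\nu!\leq e^{j+\nu K}$, the claim follows.

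We now insert \eqref{taylor} in $B=\sum_\nu\ad_{[G]}^\nu[P]/\nu!$ and apply $\Pi_{4m}$. By \eqref{lie}, the terms involving $\mathcal R$ and the terms with $\nu\geq K$ contribute $\cO(r^K)$. For the finitely many remaining terms, we have $j'\leq K^2\leq4m$, so the commutators may be computed before truncation. By \eqref{BNF}, their sum is $N_K$ plus finitely many terms $h^{k/2}T'_k$ with $k\geq K$ and $\deg T'_k\leq k$. Each of these is $\cO(r^K)$.
\end{proof}

The next lemma bounds the coupling with the modes that were discarded.

\begin{lemma}\label{lem4}
Let $Z=R_+P(1-R_-R_+)$. Then $\|\Pi_{4m}UZ\|\leq C_Kr^KC^m\tau^{-2m}$.
\end{lemma}

\begin{proof}
The operator $(1-R_-R_+)^*$ has norm at most $C^m$ and vanishes on the range of $1_{[0,M]}(\cN')$. By \eqref{A2} for $b^*$,
$$|(Zu)_\alpha|=\big|\big(u,(1-R_-R_+)^*P^*\psi_\alpha\big)\big|\leq C^mM^{-M/2}\|(b^*)^{\otimes M}P^*\psi_\alpha\|\,\|u\| .$$
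Let $|\alpha|\leq6m$. The vector $(b^*)^{\otimes(M-j)}\psi_\alpha$ has norm at most $C^mM^{(M-j)/2}$, and it vanishes for $j<2m$. The Leibniz formula and Lemma~\ref{lem1} therefore give
$$\|\Pi_{6m}Z\|\leq C^m\sum_{j=2m}^M\frac{M^{j/2}\kappa_j}{j!}\leq C_Kr^KC^m\tau^{-2m}.$$
The matrix $[G]$ changes the level by less than $K$, and $2m\geq K^2$. So only the powers $[G]^\nu$ with $\nu\geq K$ contribute to $\Pi_{4m}U(1-\Pi_{6m})$. By \eqref{offdiag}, the norm of this matrix is at most
$$\tau^{-2m}\sum_{\nu\geq K}\frac{(C_KrM)^\nu}{\nu!}\leq C_Kr^Ke^M\tau^{-2m}.$$
As $\|U\|+\|Z\|\leq C^m$, the lemma follows.
\end{proof}

We now combine the two estimates. Let $|z|\leq\mu$ and $J=\Pi_m$. We push the low eigenvalues out of the disk by setting
$$\tilde P=P+hm\,R_-U^{-1}JUR_+,\qquad\tilde B=\Pi_{4m}B\Pi_{4m}+hmJ-z\quad\text{on }\cF_{4m}.$$
On $\cF_{4m}$, the matrices of $b_j$ and $a_j$ are adjoint to each other. By \eqref{c0}, the level-preserving matrix $h[T_2]_{4m}+hmJ-z$ thus has real part at least $\mu$, since $A_0$ is large. By Lemma~\ref{lem3}, it differs from $\tilde B$ by at most $C_Kr^3$ in the norm $\|\cdot\|_\tau$. A Neumann series gives
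$$\|\tilde B^{-1}\|_\tau\leq2/\mu,\qquad\|\tilde B\|\leq C\mu .$$

Let $u\in\mathscr S(\rr^n)$, $g=(\tilde P-z)u$ and $w=UR_+u$. Applying $\Pi_{4m}UR_+$ to $g$, we get
$$\tilde B\,\Pi_{4m}w=\Pi_{4m}UR_+g-\Pi_{4m}B(1-\Pi_{4m})w-\Pi_{4m}UZu .$$
Since $[N_K]$ preserves the levels, Lemma~\ref{lem3} gives $\|\Pi_{4m}B(1-\Pi_{4m})\|_\tau\leq C_Kr^K$. We deduce from \eqref{offdiag} and Lemma~\ref{lem4} that
\begin{equation}\label{int}
\big|\Pi_{2m}\big(w-\tilde B^{-1}\Pi_{4m}UR_+g\big)\big|\leq C_Kr^{K-2}C^m\tau^{-2m}\|u\| .
\end{equation}
We may assume that $C_Kr^{K-2}\leq1$ here. On the other hand, \eqref{offdiag} gives
$$|\Pi_mR_+u|=|\Pi_mU^{-1}w|\leq C^m\big(|\Pi_{2m}w|+\tau^{-m}\|u\|\big),$$
and we have $(P-z)u=g-hmR_-U^{-1}Jw$. Lemma~\ref{lem2} and \eqref{int} therefore yield
$$\|u\|_d\leq C^m\big(h^{-1}\|g\|_d+\tau^{-m}\|u\|\big).$$
The constant $C$ does not depend on $\tau$ or $K$. For $\tau\geq2C$, we conclude that
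\begin{equation}\label{apriori}
\|u\|_d\leq C^mh^{-1}\|(\tilde P-z)u\|_d,\qquad u\in\mathscr S(\rr^n).
\end{equation}

Choose $\chi_1\in C_0^\infty(\rr^{2n})$ with $\inf\re(p_0+\chi_1)>0$. For small $h$ and $\mu$, the operator $P+\chi_1^w-z$ has an inverse with symbol in $S(1)$. It differs from $\tilde P-z$ by a compact operator mapping $L^2$ to $\mathscr S$. Hence $\tilde P-z$ is Fredholm of index $0$, and $(\tilde P-z)u\in\mathscr S$ implies $u\in\mathscr S$. By \eqref{apriori}, it has an inverse $\tilde R$, whose norm for $\|\cdot\|_d$ is at most $C^m/h$.

The operator $\tilde P^*$ has the same form as $\tilde P$, with $(a,b,\phi,\psi,G)$ replaced by $(b^*,a^*,\psi,\phi,-G^*)$. The norms $\|\cdot\|_d$ built on $\cN$ and on $\cN'$ agree up to a factor $C^d$. So $\tilde R^*$ obeys the same bound as $\tilde R$. By duality and interpolation in the scale of the powers of $1+\cN/d$,
\begin{equation}\label{L2}
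\|\tilde R\|_{\mathscr L(L^2)}\leq C^m/h .
\end{equation}

We introduce the matrices
$$\Theta(z)=hm\,JUR_+\tilde RR_-U^{-1}J,\qquad\mathcal E(z)=\Theta(z)-hm\,J\tilde B^{-1}J .$$
We apply \eqref{int} and \eqref{L2} to $g=hmR_-U^{-1}Jw_0$, for $w_0\in\cF_M$. This gives $\|\mathcal E\|\leq C_Kr^{K-2}C^m\tau^{-2m}$. We now fix $\tau$ large enough, independently of $K$, and this fixes $c_*$. Then
\begin{equation}\label{calE}
\|\mathcal E(z)\|\leq C_Kr^{K-2}.
\end{equation}
If $s=\infty$, we restore at this point the original operator $P$ in the definition of $\tilde P$, leaving $B$ unchanged. The perturbation is $\cO(h^\infty)$, while $C^m$ is bounded by a fixed power of $1/h$. Thus \eqref{L2} and \eqref{calE} persist.

We finally put $L=4m$ and
$$E(z)=\tilde B\,\big(1-hm\tilde B^{-1}J-\mathcal E\big)=\Pi_{4m}B\Pi_{4m}-z-\tilde B\mathcal E .$$
Assertion $(ii)$ follows from Lemma~\ref{lem3} and \eqref{calE}. The factor in parentheses is block triangular, with diagonal blocks $1-\Theta$ and $1$. Hence
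$$\det E=\det\tilde B\cdot\det(1-\Theta),\qquad(1-\Theta)^{-1}=JE^{-1}\tilde BJ\ \text{ on }\Ran J .$$
Now $\det(1-\Theta(z))$ is the perturbation determinant $\det\big((P-z)(\tilde P-z)^{-1}\big)$. By the Weinstein--Aronszajn formula \cite[Chapter IV, \S6]{Ka}, its zeros are the eigenvalues of $P$, with their algebraic multiplicities. This proves $(i)$. Assertion $(iii)$ follows from \eqref{L2}, the bound $\|E^{-1}\|\geq1/(C\mu)$, and the identity
$$(P-z)^{-1}=\tilde R+hm\,\tilde RR_-U^{-1}(1-\Theta)^{-1}JUR_+\tilde R .$$

It remains to justify Remark~\ref{rem}. For $K=3$ we have $U=1$, so $\tilde P$ and $B$ depend affinely on $P$. This gives $(a)$. A rescaling of the $a_j,b_j$ affects the statement of Lemma~\ref{lem2} only through its constant, so $d$ and $m$ may be kept. It leaves $\tilde P$ unchanged and conjugates $E$ by a diagonal matrix. This gives $(b)$, and completes the proof.\qed

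\section{Proof of Theorem~\ref{th4}}\label{proof2}

For $s<\infty$, the bound $\sum_l|l|^je^{-|l|^{1/s}}\leq C^{j+1}j!^s$ shows that $W_\omega$ is of class $s$. The assumption $\mu_s(h)\ll\mu\ll1$ is used through its two consequences
\begin{equation}\label{super}
\log\frac1h\ll\frac\mu h,\qquad\log\frac1{\varrho(C\mu^{1/2}/h)}\ll\frac\mu h\quad\text{for every } C>0 .
\end{equation}
All the estimates below are uniform for $\sup|\omega_l|\leq3$. We keep the dilation and the notation $g^w$ of Section~\ref{proof1}, and we put
$$\hbar=h/\mu,\qquad\cP=P_\omega/\mu,\qquad\cQ=\hbar Q .$$

Fix $R>0$. Let $M=\lfloor A/\hbar\rfloor$, where $A$ is a new large constant. Let $\Pi$ be the orthogonal projection onto the standard Hermite functions of degree at most $M$, and let $\Pi'=1-\Pi$. If $\mathcal T$ is the isometric Gaussian wave packet transform, then
$$(g^wu,u)=\int g(h^{1/2}X)|\mathcal Tu(X)|^2dX+\cO(h)\|u\|^2,\qquad g\in S(1).$$
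For $u\in\Ran\Pi'$ and $M$ large, at least half of the mass of $|\mathcal Tu|^2$ lies in $\{|X|^2\geq M\}$. Indeed, radial weights are diagonal in the Hermite basis, and in degree $k$ the variable $|X|^2/2$ has the Gamma law of parameter $k+n$. For $A$ large, it follows that $\re(\cP u,u)\geq(R+1)\|u\|^2$ on $\Ran\Pi'$.

For $|\zeta|\leq R$, we may thus form the Schur complement
$$\cS(\zeta)=\Pi(\cP-\zeta)\Pi-\Pi\cP\Pi'\big(\Pi'(\cP-\zeta)\Pi'\big)^{-1}\Pi'\cP\Pi .$$
It is holomorphic in $\zeta$ and in the $\omega_l$, and the zeros of its determinant are the eigenvalues of $\cP$. We set
$$u_h(\zeta;\omega)=\hbar^n\log|\det\cS(\zeta)|,\qquad u(\zeta)=\frac1{(2\pi)^n}\int_{|X|^2\leq2A}\log|q(X)-\zeta|\,dX .$$
The function $u$ is continuous. In $D(0,R)$ we have $\Delta u_h=2\pi\nu_h(P_\omega)$ and, for $A$ large, $\Delta u=2\pi\nu_\rr$.

Taylor's formula gives $\|(\cP-\cQ)\Pi\|+\|\Pi(\cP-\cQ)\|=\cO(\mu^{1/2}+\hbar)$. The operators $\cQ\Pi$ and $\Pi\cQ$ are uniformly bounded, and $\Pi'\cQ\Pi$ has rank $\cO(M^{n-1})$. Hence $\cS(\zeta)$ equals $\Pi(\cQ-\zeta)\Pi$, up to a term of norm $o(1)$ and a bounded term of rank $\cO(M^{n-1})$. Its singular values $s_j$ therefore satisfy Szeg\H{o}'s formula
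\begin{equation}\label{szego}
\hbar^n\sum_j\varphi(s_j)\longrightarrow\frac1{(2\pi)^n}\int_{|X|^2\leq2A}\varphi(|q(X)-\zeta|)\,dX,\qquad\varphi\in C(\rr).
\end{equation}
To see this, it suffices to take $\varphi(t)=t^{2k}$. One removes the inner projections $\Pi$, at the cost of a bounded operator of rank $\cO(M^{n-1})$, and computes the trace on monomials in the creation and annihilation operators.

Taking $\varphi(t)=\log\max(t,\eta)$ and letting $\eta\to0$, we obtain, for each $\zeta$,
\begin{equation}\label{up}
u_h(\zeta;\omega)\leq u(\zeta)+o(1).
\end{equation}
For the lower bound, we fix a regular value $\zeta\in D(0,R)$ of $q:\rr^{2n}\to\cc$. Such values are dense, by Sard's theorem.

\begin{lemma}\label{lem5}
For $\eta\geq M^{-1/2}$, the matrix $\cS(\zeta)$ has at most $C\eta^2M^n$ singular values in $[0,\eta]$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is small. For $v\in\Ran\Pi$, the vector $\tilde v=v-(\Pi'(\cP-\zeta)\Pi')^{-1}\Pi'\cP v$ satisfies $(\cP-\zeta)\tilde v=\cS(\zeta)v$ and $\|\tilde v\|\geq\|v\|$. It is therefore enough to bound the cardinality of an orthonormal system $(v_j)$ with $\|(\cP-\zeta)v_j\|\leq\eta$.

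We use the calculus and the wave packet transform with parameter $\hbar$. Modulo $\cO(\hbar)$, the operator $\cP$ has the symbol $\tilde p(Y)=\mu^{-1}(p_0+W_\omega)(\mu^{1/2}Y)$. The symbol $1+\tilde p$ is uniformly elliptic for the order function $1+\min(|Y|^2,1/\mu)$. Hence $e=(\tilde p-\zeta)/(1+\tilde p)$ is bounded in $S(1)$, and
$$\int|e|^2|\mathcal Tv_j|^2dY=\|\mathrm{Op}^w_\hbar(e)v_j\|^2+\cO(\hbar)\leq C\eta^2 .$$
So half of the mass of each $|\mathcal Tv_j|^2$ lies in a set $\{|e|\leq C'\eta\}$. This set is bounded, and its volume is $\cO(\eta^2)$ because $\zeta$ is a regular value and $\tilde p\to q$ in $C^2_{\rm loc}$. Bessel's inequality $\sum_j|\mathcal Tv_j|^2\leq(2\pi\hbar)^{-n}$ concludes the proof.
\end{proof}

The next lemma shows that the Fourier modes $|l|\leq C\mu^{1/2}/h$ in \eqref{W} suffice to act on these singular values.

\begin{lemma}\label{lem6}
Let $B=\Pi B\Pi$ have trace norm $\cO(M^{n-1})$. There is a trigonometric polynomial $g=\sum_{|l|\leq\ell}c_le^{il\cdot X}$, with $\ell=C\mu^{1/2}/h$ and $|c_l|\leq h^{-C}$, such that
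$$\big\|\big(\chi(g-j^2g)\big)^w-B\big\|\leq C/M .$$
\end{lemma}

\begin{proof}
Let $\beta$ be the Weyl symbol of $B$ for the quantization with $h=1$. Then $\|\beta\|_{L^\infty}\leq2^n\|B\|_{\rm tr}\leq CM^{n-1}$. Choose $\theta\in\mathscr S(\rr^{2n})$ with $\theta(0)=1$ and $\hat\theta$ compactly supported, and put
$$\beta_1(X)=\beta(X)\big(1-\theta(M^{1/2}X)\big)^3 .$$
This symbol vanishes to third order at $0$, and
$$\|(\beta-\beta_1)^w(x,D_x)\|\leq\pi^{-n}\|\beta-\beta_1\|_{L^1}\leq CM^{-n}\|\beta\|_{L^\infty}\leq C/M .$$

The function $\beta$ is a combination of Hermite functions of $\sqrt2X$ of degree at most $2M$. Hence $|\partial^\gamma\beta(X)|+|\hat\beta(X)|\leq C_\gamma C^Me^{-|X|^2/C}$. Moreover, $\hat\beta_1$ is the convolution of $\hat\beta$ with a measure of bounded mass supported in a ball of radius $\cO(M^{1/2})$. Therefore $\hat\beta_1$ and the derivatives of $\beta_1$ are $\cO(e^{-|X|^2/C'})$ for $|X|\geq C'M^{1/2}$.

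Let $\beta_2(X)=\beta_1(h^{-1/2}X)$. By the Poisson formula, the $2\pi$-periodization of $\beta_2$ has the Fourier coefficients $c_l=(2\pi)^{-2n}h^n\hat\beta_1(h^{1/2}l)$. Let $g$ be its partial Fourier sum over $|l|\leq C'(M/h)^{1/2}$. We have $M\gg\log(1/h)$ and $hM\to0$. So $g-\beta_2=\cO(h^\infty)$ on the unit ball, with all its derivatives, and $(1-\chi)\beta_2=\cO(h^\infty)$ in $S(1)$. In particular $j^2g=\cO(h^\infty)$. Thus $\chi(g-j^2g)=\beta_2+\cO(h^\infty)$ in $S(1)$, which proves the lemma.
\end{proof}

Let $\sup|\omega_l|\leq1$. We write the singular value decomposition $\cS(\zeta)=\sum_js_j(\cdot,e_j)f_j$, and set
$$B=\sum_{s_j\leq M^{-1/2}}(\cdot,e_j)f_j,\qquad\delta=h^{N}\varrho(\ell),$$
where $N$ is a large constant. By Lemma~\ref{lem5}, $B$ has rank $\cO(M^{n-1})$, so Lemma~\ref{lem6} applies. We define $\omega'$ by
$$\omega'_l=\omega_l+\frac{\mu\,\delta\,c_l}{\eps_0\varrho(|l|)}\quad\text{for }|l|\leq\ell,\qquad\omega'_l=\omega_l\quad\text{otherwise}.$$
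For $N$ large, we have $|\omega'_l-\omega_l|\leq h^{4n+2}$.

Replacing $\omega$ by $\omega'$ adds $\delta B+\cO(\delta/M)$ to $\cP$, and hence also to $\cS(\zeta)$. The singular values of $\cS(\zeta)+\delta B$ are at least $\max(s_j,\delta)$. Consequently,
$$u_h(\zeta;\omega')\geq\hbar^n\sum_j\log\max(s_j,\delta)-C/M .$$
We split this sum in three parts, using a small fixed $\eta>0$.
\begin{itemize}
\item The terms with $s_j\leq M^{-1/2}$ contribute at least $-CM^{-1}\log(1/\delta)$. This is $o(1)$ by \eqref{super}.
\item The terms with $M^{-1/2}<s_j\leq\eta$ contribute at least $-C\eta$, by Lemma~\ref{lem5} and a dyadic summation.
\item The other terms contribute at least $\hbar^n\sum_j\log\max(s_j,\eta)\geq u(\zeta)-o(1)$, by \eqref{szego}.
\end{itemize}
Together with \eqref{up}, this provides deterministic positive numbers $\eps_h\to0$ with the following property. The function
$$w(\omega)=u(\zeta)+\eps_h-u_h(\zeta;\omega)$$
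is nonnegative for $\sup|\omega_l|\leq3$, and $w(\omega')\leq2\eps_h$ for every $\omega$ as above.

We next pass from $\omega'$ to $\omega$. For small $h$, there are at most $h^{-2n}$ indices with $|l|\leq\ell$. Let $\xi$ be uniformly distributed in the polydisk of radius $h^{2n+1}$ in these coordinates, independently of $\omega$. Since $w$ is plurisuperharmonic, $\mathbb E_\xi\,w(\omega'+\xi)\leq2\eps_h$. For fixed $\omega$, the laws of $\omega'+\xi$ and $\omega+\xi$ are at distance $\cO(h)$ in total variation. Markov's inequality thus gives
$$\mathbb P_\xi\big(w(\omega+\xi)>\eps_h^{1/2}\big)\leq2\eps_h^{1/2}+\cO(h).$$
We integrate this with respect to $\omega$. The laws of $\omega+\xi$ and $\omega$ are also at distance $\cO(h)$ in total variation. It follows that $u_h(\zeta;\omega)\to u(\zeta)$ in probability.

Finally, choose a countable dense set of regular values. Every sequence $h\to0$ has a subsequence along which, almost surely, $u_h\to u$ at all these points. The $u_h$ are subharmonic and uniformly bounded above. By \cite[Theorem 4.1.9]{Ho1}, they are precompact in $L^1_{\rm loc}$. Along a convergent subsequence, the subharmonic limit $v$ satisfies $v\geq\limsup u_h$ everywhere, with equality almost everywhere. Thus $v\leq u$ almost everywhere, by \eqref{up}. Also $v\geq u$ on a dense set, hence everywhere by upper semicontinuity. So $v=u$. Applying $\Delta$ and recalling that $R$ is arbitrary, we obtain $\nu_h(P_\omega)\to\nu_\rr$ in probability.\qed

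\section{Appendix}\label{appendix}

Let $q$ be a quadratic form on $\rr^{2n}$ with $\re q\geq0$. Its Hamilton map $F$ is defined by $q(X;Y)=\sigma(X,FY)$, where $\sigma$ is the symplectic form. Its singular space \cite{HPS0} is
$$\rr^{2n}\cap\bigcap_{j=0}^{2n-1}\operatorname{Ker}\big(\re F(\im F)^j\big).$$
When this space is zero, we use the following facts; see \cite{S74,HSV} for the elliptic case and \cite{HPS0,V2,V3} in general. The map $F$ has no real eigenvalue. The sums $V^+$ and $V^-$ of its generalized eigenspaces for the eigenvalues in the upper and lower half-planes are Lagrangian planes on which $q$ vanishes. They are the graphs $\xi=B^\pm x$ of symmetric matrices with $\pm\im B^\pm>0$.

We take for $(a_j)$ a basis of the span of the components of $D_x-B^+x$. We take for $(b_j)$ the basis of the span of the components of $D_x-B^-x$ such that $[a_j,b_k]=\delta_{jk}$. This gives \eqref{Q}, and the $\lambda_j$ are the eigenvalues of $-2iF$ on $V^+$. A change of the basis $(a_j)$ replaces $\Lambda$ by an arbitrary similar matrix. The Gaussians $\phi$ and $\psi$ are multiples of $e^{iB^+x\cdot x/2}$ and $e^{i\overline{B^-}x\cdot x/2}$, whose scalar product is not zero.

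The matrix $([a_j,a_k^*])$ is positive definite. So the span of the $a_j$ has a basis with $[\tilde a_j,\tilde a_k^*]=\delta_{jk}$, and we put $\cN=\sum\tilde a_j^*\tilde a_j$. This selfadjoint operator has spectrum $\nn$. The range of $1_{[0,m]}(\cN)$ consists of the products of $\phi$ with the polynomials of degree at most $m$, and is spanned by the $\phi_\alpha$ with $|\alpha|\leq m$. We define $\cN'$ in the same way from the $b_j^*$. Everything below also holds with $(b^*,\cN',\psi_\alpha)$ in place of $(a,\cN,\phi_\alpha)$.

Every operator that is linear in $(x,D_x)$ is a combination of the $\tilde a_j$ and $\tilde a_j^*$. For $X_1,\dots,X_k$ in a fixed finite set of such operators, we therefore have
\begin{equation}\label{A1}
\|X_1\cdots X_ku\|\leq C^k\|(k+\cN)^{k/2}u\| .
\end{equation}
In particular, $\|\phi_\alpha\|\leq C^{1+|\alpha|}$.

We write $a^{\otimes k}u=(a_{i_1}\cdots a_{i_k}u)_{i_1,\dots,i_k}\in L^2(\rr^n)\otimes(\cc^n)^{\otimes k}$. Distinct eigenspaces of $\cN$ have orthogonal images under $a^{\otimes k}$. If $\cN u=lu$ and $k\leq l$, then
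$$C^{-1}(l-k)\|a^{\otimes k}u\|^2\leq\|a^{\otimes(k+1)}u\|^2\leq C(l-k)\|a^{\otimes k}u\|^2 .$$
Since $l(l-1)\cdots(l-k+1)\geq(l/e)^k$, it follows that
\begin{equation}\label{A2}
\|1_{[k,\infty[}(\cN)\,\cN^{k/2}u\|\leq C^k\|a^{\otimes k}u\| .
\end{equation}
Treating separately the eigenvalues $l\geq2d$ and $l<2d$, we also get
\begin{equation}\label{A3}
\|a^{\otimes(d-j)}u\|\leq(C/d)^{j/2}\big(\|a^{\otimes d}u\|+(Cd)^{d/2}\|u\|\big),\qquad0\leq j\leq d .
\end{equation}
Finally, \eqref{A1} and \eqref{A2} show that $\|(1+\cN/d)^{d/2}u\|$ and $\|(1+\cN'/d)^{d/2}u\|$ agree up to a factor $C^d$.

\begin{thebibliography}{99}

\bibitem{BE} D. Bakry, M. \'Emery, \textit{Diffusions hypercontractives}, S\'eminaire de Probabilit\'es XIX, Lecture Notes in Math. 1123, Springer (1985).

\bibitem{BMS} W. Bordeaux Montrieux, J. Sj\"ostrand, \textit{Almost sure Weyl asymptotics for non-self-adjoint elliptic operators on compact manifolds}, Ann. Fac. Sci. Toulouse Math. 19 (2010).

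\bibitem{Ch} T. Christiansen, \textit{Several complex variables and the distribution of resonances in potential scattering}, Comm. Math. Phys. 259 (2005).

\bibitem{Da} E. B. Davies, \textit{Pseudo-spectra, the harmonic oscillator and complex resonances}, Proc. R. Soc. Lond. A 455 (1999).

\bibitem{DSZ} N. Dencker, J. Sj\"ostrand, M. Zworski, \textit{Pseudospectra of semiclassical (pseudo-)differential operators}, Comm. Pure Appl. Math. 57 (2004).

\bibitem{DS} M. Dimassi, J. Sj\"ostrand, \textit{Spectral asymptotics in the semi-classical limit}, Cambridge University Press (1999).

\bibitem{GS} C. G\'erard, J. Sj\"ostrand, \textit{Semiclassical resonances generated by a closed trajectory of hyperbolic type}, Comm. Math. Phys. 108 (1987).

\bibitem{HaS} M. Hager, J. Sj\"ostrand, \textit{Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators}, Math. Ann. 342 (2008).

\bibitem{HSS} F. H\'erau, J. Sj\"ostrand, C. Stolk, \textit{Semiclassical analysis for the Kramers--Fokker--Planck equation}, Comm. Partial Differential Equations 30 (2005).

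\bibitem{Hi} M. Hitrik, \textit{Boundary spectral behavior for semiclassical operators in dimension one}, Int. Math. Res. Not. (2004).

\bibitem{HLSZ} M. Hitrik, R. Lascar, J. Sj\"ostrand, M. Zerzeri, \textit{Semiclassical Gevrey operators in the complex domain}, Ann. Inst. Fourier 73 (2023).

\bibitem{HPS0} M. Hitrik, K. Pravda-Starov, \textit{Spectra and semigroup smoothing for non-elliptic quadratic operators}, Math. Ann. 344 (2009).

\bibitem{HPS1} M. Hitrik, K. Pravda-Starov, \textit{Semiclassical hypoelliptic estimates for non-selfadjoint operators with double characteristics}, Comm. Partial Differential Equations 35 (2010).

\bibitem{HPS2} M. Hitrik, K. Pravda-Starov, \textit{Eigenvalues and subelliptic estimates for non-selfadjoint semiclassical operators with double characteristics}, Ann. Inst. Fourier 63 (2013).

\bibitem{HSV} M. Hitrik, J. Sj\"ostrand, J. Viola, \textit{Resolvent estimates for elliptic quadratic differential operators}, Anal. PDE 6 (2013).

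\bibitem{Ho1} L. H\"ormander, \textit{The analysis of linear partial differential operators I}, Springer (1983).

\bibitem{Ho2} L. H\"ormander, \textit{Symplectic classification of quadratic forms, and general Mehler formulas}, Math. Z. 219 (1995).

\bibitem{KK} N. Kaidi, P. Kerdelhu\'e, \textit{Forme normale de Birkhoff et r\'esonances}, Asymptot. Anal. 23 (2000).

\bibitem{Ka} T. Kato, \textit{Perturbation theory for linear operators}, Springer (1966).

\bibitem{Ma} S. Malkov, \textit{Harmonic approximation and resolvent estimates for semiclassical non-self-adjoint operators}, arXiv:2601.17643.

\bibitem{MS} A. Melin, J. Sj\"ostrand, \textit{Bohr--Sommerfeld quantization condition for non-selfadjoint operators in dimension 2}, Ast\'erisque 284 (2003).

\bibitem{PPS} A. Parmeggiani, K. Pravda-Starov, \textit{Semiclassical hypoelliptic estimates with a big loss of derivatives}, arXiv:1305.0731.

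\bibitem{Re} N. R\'eguer, \textit{Eigenvalues of non self-adjoint Toeplitz operators near an elliptic critical value with analytic regularity}, arXiv:2603.15090.

\bibitem{S74} J. Sj\"ostrand, \textit{Parametrices for pseudodifferential operators with multiple characteristics}, Ark. Mat. 12 (1974).

\bibitem{S92} J. Sj\"ostrand, \textit{Semi-excited states in nondegenerate potential wells}, Asymptot. Anal. 6 (1992).

\bibitem{S08} J. Sj\"ostrand, \textit{Eigenvalue distributions and Weyl laws for semi-classical non-self-adjoint operators in 2 dimensions}, arXiv:0804.4052.

\bibitem{V1} J. Viola, \textit{Resolvent estimates for non-selfadjoint operators with double characteristics}, J. Lond. Math. Soc. 85 (2012).

\bibitem{V2} J. Viola, \textit{Non-elliptic quadratic forms and semiclassical estimates for non-selfadjoint operators}, Int. Math. Res. Not. (2013).

\bibitem{V3} J. Viola, \textit{Spectral projections and resolvent bounds for partially elliptic quadratic differential operators}, J. Pseudo-Differ. Oper. Appl. 4 (2013).

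\end{thebibliography}

\end{document}
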